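\documentclass[12pt]{article}

\usepackage{amssymb, amsmath, amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\Ho}{\mathsf{HoBand}}
\newcommand{\Ext}{\mathsf{Ext}}
\newcommand{\Tor}{\mathsf{Tor}}
\newcommand{\flag}{\mathsf{flag}}
\newcommand{\first}{\mathsf{first}}
\newcommand{\last}{\mathsf{last}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\act}{/\!\!/}
\newcommand{\stars}{\begin{center}$*$\quad $*$\quad $*$\end{center}}

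\begin{document}

\begin{large}
\noindent\textbf{The homotopy theory of finite idempotent semigroups}
\end{large}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
Let $S$ be a finite idempotent semigroup. The irreducible modules of its semigroup algebra have dimension one. For the Solomon-Tits semigroup of set compositions, Schocker determined how these modules extend one another, and he asked how much of his description survives for arbitrary $S$. The self-extensions of the trivial module form the cohomology ring of the classifying space $BS$.

\noindent
We show that the spaces $BS$ are, up to homotopy, exactly the finite simply connected CW complexes. This proves Fiedorowicz's conjecture on classifying spaces of finite monoids, in a stronger form. Moreover, once the homology isomorphisms are inverted, the category of finite idempotent semigroups becomes equivalent to the homotopy category of finite simply connected complexes. We also compute all Ext-groups between irreducible modules when $S$ satisfies $xyxzx=xyzx$. The main tool is a procedure for attaching cells, built from the Solomon-Tits semigroup.
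\end{abstract}

\section{Introduction} \label{s1}

This paper belongs to the representation theory of finite idempotent semigroups, or \emph{bands}. The theory grew out of Tits' product on the faces of a Coxeter complex~\cite{tits} and its use by Bidigare and Brown in the study of descent algebras and random walks~\cite{bidigare,brown00,brown04}. A model case is Schocker's analysis of the Solomon-Tits algebra of the symmetric group~\cite{schocker}. At the end of his introduction, Schocker asked how far that analysis carries over to an arbitrary band.

We take up the homological part of this question. For regular bands, we give a formula for all Ext-groups between irreducible modules. For bands in general, we show that the self-extensions of the trivial module are already as complicated as they can be: bands are a complete algebraic model for finite simply connected complexes and the homotopy classes of maps between them.

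\stars

Let $F$ be a field and $S$ a band with identity. The irreducible $FS$-modules are labelled by the elements of a lattice, the support lattice of $S$. For the semigroup $\Pi_n$ of set compositions of $[n]=\{1,\ldots,n\}$, this is the partition lattice, and Schocker proved that its Hasse diagram is the Ext-quiver of $F\Pi_n$. Saliola treated all hyperplane arrangements~\cite{saliola09} and found the quiver of every \emph{left regular} band, that is, every band satisfying $xyx=xy$~\cite{saliola07}. Margolis and Steinberg found the quiver for a class of monoids which contains all bands~\cite{ms}. For left regular bands, Margolis, Saliola and Steinberg expressed all higher Ext-groups as cohomology groups of posets~\cite{mss15,mss21}.

An irreducible module of a left regular band has no self-extensions in positive degree. This fails for other bands. For the trivial module $F$, there is an isomorphism of graded algebras
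$$
\Ext^*_{FS}(F,F)\cong H^*(BS;F),
$$
where $BS$ is the classifying space of $S$. Schocker's question therefore contains the question which spaces $BS$ occur.

The latter has a history of its own. McDuff proved that every connected CW complex is homotopy equivalent to the classifying space of a discrete monoid~\cite{mcduff}, and Fiedorowicz gave a functorial version~\cite{fied84}. The monoids in these theorems are infinite. Fiedorowicz later observed that a band with five elements has classifying space $\Sph^2$, and he conjectured that every finite simply connected complex is homotopy equivalent to the classifying space of a \emph{finite} monoid~\cite{fied02}. Steinberg has computed the homology of completely simple semigroups~\cite{steinberg}, and Sweeney has produced many further finite examples, among them suspensions and spaces with torsion~\cite{sweeney}. We know of no earlier proof of the conjecture.

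\stars

Our first main result is Corollary~\ref{types}.

\begin{quote}
\emph{A CW complex is homotopy equivalent to the classifying space of a band with identity if and only if it is homotopy equivalent to a finite simply connected complex.}
\end{quote}

\noindent
The second, Theorem~\ref{equivalence}, extends this from spaces to maps.

\begin{quote}
\emph{The functor $B$ induces an equivalence from the category of bands, with the integral homology isomorphisms inverted, to the homotopy category of finite simply connected complexes.}
\end{quote}

Basic facts on classifying spaces are collected in Section~\ref{s2}. In Section~\ref{s3} we filter the bar complex by supports. This shows that $BS$ is a finite complex up to homotopy, and it yields the Ext-groups of regular bands.

The Solomon-Tits semigroup enters in Section~\ref{s4}. It allows us to encode any map from a sphere to $BN$, where $N$ is a band with identity, by an action of $\Pi_n\times N$ on a finite set.

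Our key results are Theorems~\ref{below} and~\ref{above}. The first uses this action to place a new ideal below $N$. The effect on $BN$ is to attach the desired cell, together with some unwanted $2$-spheres. The second enlarges $N$ from above and removes these spheres one at a time. Both constructions preserve finiteness and idempotency. The two main results are deduced in Sections~\ref{s6} and~\ref{s7}.

\stars

The bands we construct are large, and we do not know the least order of a band with a given homotopy type, even for the complex projective plane. Regular bands do not realise all homotopy types (Remark~\ref{not-regular}). It would be interesting to know whether any proper variety of bands does. The descending Loewy series, which Schocker also determined for $\Pi_n$, is not treated here for general bands.

\section{Classifying spaces} \label{s2}

Bands are finite and non-empty throughout. A band is \emph{unital} if it has an identity. Homomorphisms and subsemigroups need not respect identities, while a \emph{submonoid} shares the identity of the ambient monoid. We write $S^+$ and $S^0$ for $S$ with a new identity and a new zero adjoined, respectively. Standard homotopy theory is used as in~\cite{hatcher}.

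The \emph{classifying space} $BS$ of a semigroup $S$ has an $n$-simplex $[x_1|\cdots|x_n]$ for each $n\ge0$ and each $n$-tuple in $S$. The faces of this simplex arise by dropping $x_1$, multiplying two neighbours, or dropping $x_n$. We denote the cellular chain complex by $C_*(S)$ and its homology by $H_*(S)$. Thus
$$
\partial[x|y]=[y]-[xy]+[x],\qquad
\partial[x|y|z]=[y|z]-[xy|z]+[x|yz]-[x|y].
$$
Subsemigroups give subcomplexes, and this respects intersections.

For a small category, in particular for a poset, we define $B$ in the same way, composing arrows from left to right. The result is naturally homotopy equivalent to the usual classifying space, in which degenerate simplices are collapsed~\cite[Appendix~A]{segal}. Hence $B(M\times N)\simeq BM\times BN$ for monoids $M$ and $N$. Furthermore, $BS$ is the usual classifying space of the monoid $S^+$, so the inclusion $BS\subseteq BS^+$ is a homotopy equivalence.

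If $S$ is a band, then $BS$ is \emph{simply connected}, because the cell $[x|x]$ kills the loop $[x]$. A homomorphism of bands therefore induces a homotopy equivalence if and only if it induces an isomorphism on $H_*$. We call such a homomorphism a \emph{weak equivalence}. For maps into simply connected spaces, we need not distinguish free from based homotopy.

Let $M$ be a monoid and $\Lambda$ a right $M$-set. The category $\Lambda\act M$ has object set $\Lambda$ and an arrow $\lambda\to\lambda x$ for each $\lambda\in\Lambda$, $x\in M$. Its classifying space $B(\Lambda,M)$ projects onto $BM$. For a right $\Z M$-module $V$, the bar complex $C_*(V;M)$ has terms $V\otimes\Z[M^n]$ and homology $H_*(V;M)=\Tor_*^{\Z M}(V,\Z)$. For $V=\Z\Lambda$, it is the cellular chain complex of $B(\Lambda,M)$. For left modules we write $H_*(M;V)$.

\begin{lemma} \label{contr}
If $e$ is an idempotent of a monoid $M$, then $B(eM,M)$ is contractible. If $M$ has a left zero or a right zero, then $BM$ is contractible.
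\end{lemma}

\begin{proof}
The $M$-set $eM$ is a retract of $M$, and $1$ is an initial object of $M\act M$. If $e$ is a left zero, then $B(eM,M)=BM$. The remaining case is symmetric.
\end{proof}

We need the following form of Shapiro's lemma, and also its mirror image for left modules.

\begin{lemma} \label{shapiro}
Let $N$ be a subsemigroup of a monoid $M$. Suppose $N$ has an identity $u$, and $\Z[uM]$ is a projective left $\Z N$-module. Then, for every right $\Z N$-module $V$, the map $v\mapsto v\otimes u$ induces an isomorphism
$$
H_*(V;N)\cong H_*(V\otimes_{\Z N}\Z[uM];M).
$$
\end{lemma}

\begin{proof}
The functor $-\otimes_{\Z N}\Z[uM]$ is exact and takes free modules to projective modules. Hence both sides are homological functors of $V$ which vanish on free modules in positive degrees. They agree in degree zero.
\end{proof}

Call a pair $(Y,Y_0)$ of simply connected CW complexes \emph{thin} if $H_*(Y,Y_0)$ is free abelian and concentrated in degree $2$.

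\begin{lemma} \label{thin}
Let $(Y,Y_0)$ be thin and $X$ simply connected. Every map $f:Y_0\to X$ extends to $Y$, and the extension can be chosen to induce any homomorphism $H_2(Y)\to H_2(X)$ which extends $f_*$. A map $Y\to X$ is determined up to homotopy by its restriction to $Y_0$ and its effect on $H_2$.
\end{lemma}

\begin{proof}
Lift a basis of $H_2(Y,Y_0)$ to $H_2(Y)=\pi_2(Y)$. The resulting map $Y_0\vee\bigvee\Sph^2\to Y$ is a homology isomorphism, hence a homotopy equivalence. All claims now follow from $\pi_2(X)=H_2(X)$.
\end{proof}

\section{Support structure and Ext-groups} \label{s3}

Let $S$ be a unital band. We recall from~\cite{brown04} that there are a finite lattice $L$ and a surjective \emph{support map} $\sigma:S\to L$ such that
\begin{equation} \label{support}
\sigma(xy)=\sigma(x)\wedge\sigma(y),
\qquad
\sigma(x)\le\sigma(y)\iff xyx=x.
\end{equation}
Let $\Bbbk$ be $\Z$ or a field. For $\alpha\in L$, let $\Bbbk_\alpha$ denote $\Bbbk$ with $x\in S$ acting, on either side, as $1$ if $\sigma(x)\ge\alpha$ and as $0$ otherwise. Over a field these are the irreducible modules. The least element of $L$ gives the trivial module.

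For each $\gamma\in L$, choose $e_\gamma\in S$ with support $\gamma$. For $\alpha\le\gamma$, consider the following posets, ordered by inclusion:
\begin{align*}
\LL(\alpha,\gamma)&=\{\,Sx\mid Sx\subsetneq Se_\gamma,\ \sigma(x)\ge\alpha\,\},\\
\RR(\alpha,\gamma)&=\{\,xS\mid xS\subsetneq e_\gamma S,\ \sigma(x)\ge\alpha\,\}.
\end{align*}
We identify them with their order complexes and write $*$ for the join. The empty complex has reduced homology $\Bbbk$ in degree $-1$. The band $S$ is \emph{regular} if it satisfies $xyxzx=xyzx$.

The next proof combines the filtration by ideals used by Nico~\cite{nico} with resolutions by chains of principal ideals, as in~\cite{mss15,mss21}.

\begin{theorem} \label{ext}
Let $\alpha,\beta\in L$. Then $\Tor_*^{\Bbbk S}(\Bbbk_\beta,\Bbbk_\alpha)$ is the homology of a complex with a finite filtration whose quotients are indexed by $\gamma\in L$. The quotient indexed by $\gamma$ has homology
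$$
\tilde H_{*-1}\big(\LL(\beta,\gamma)*\RR(\alpha,\gamma);\Bbbk\big)
$$
if $\gamma\ge\alpha\vee\beta$, and is acyclic otherwise.

If $S$ is regular, then $\Tor_*^{\Bbbk S}(\Bbbk_\beta,\Bbbk_\alpha)$ is the direct sum of these groups. In particular, for every field $F$,
$$
\Ext^i_{FS}(F_\alpha,F_\beta)\cong
\bigoplus_{\gamma\ge\alpha\vee\beta}
\tilde H^{i-1}\big(\LL(\beta,\gamma)*\RR(\alpha,\gamma);F\big).
$$
\end{theorem}

\begin{proof}
Let $\mathbf P$ and $\mathbf P'$ be the unnormalised bar resolutions of the right module $\Bbbk_\beta$ and the left module $\Bbbk_\alpha$. The complex $C=\mathbf P\otimes_{\Bbbk S}\mathbf P'$ has a basis of symbols $[x_1|\cdots|x_a]\,s\,[y_1|\cdots|y_b]$, and its differential can only lower $\sigma(s)$. A linear extension of $L$ therefore gives a filtration. Its quotient $C_\gamma$ is spanned by the symbols with $\sigma(s)=\gamma$.

\emph{Step 1.} Put $e=e_\gamma$ and $D=\sigma^{-1}(\gamma)$. By~\eqref{support}, multiplication $(Se\cap D)\times(eS\cap D)\to D$ is a bijection, with inverse $s\mapsto(se,es)$. Hence
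$$
C_\gamma\cong(\mathbf P\otimes_{\Bbbk S}V)\otimes_\Bbbk(V'\otimes_{\Bbbk S}\mathbf P'),
$$
where $V=\Bbbk[Se]/\Bbbk[Se\setminus D]$ and $V'=\Bbbk[eS]/\Bbbk[eS\setminus D]$.

For a left ideal $U$ of $S$, the modules
$$
\bigoplus_{Sx_0\subsetneq\cdots\subsetneq Sx_n\subseteq U}\Bbbk[Sx_0]\qquad(n\ge0),
$$
with the simplicial differential, form a projective resolution of $\Bbbk U$. Indeed, each $x_0$ is idempotent, and the part of the complex lying over $u\in U$ is the chain complex of a poset with least element $Su$. Dividing the resolution for $Se$ by that for $Se\setminus D$, we obtain a resolution of $V$ indexed by the chains which end in $Se$. Tensoring with $\Bbbk_\beta$ leaves one copy of $\Bbbk$ for each such chain with $\sigma(x_0)\ge\beta$. The result is zero unless $\gamma\ge\beta$. In that case it is the augmented chain complex of $\LL(\beta,\gamma)$, shifted up by one.

The same argument applies to $V'$. The tensor product of the two shifted complexes is the shifted augmented chain complex of the join. This proves the first part.

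\emph{Step 2.} Suppose $S$ is regular and $\gamma\ge\alpha\vee\beta$. Let $C'_\gamma$ be the analogue of $C_\gamma$ for the unital band $eSe$. If $x\in Se$, then $Sx=Sex$ and $ex\in eSe$. Thus the principal left ideals of $eSe$ correspond to the principal left ideals of $S$ inside $Se$, and similarly on the right. By Step~1, the inclusion $C'_\gamma\to C_\gamma$ is a quasi-isomorphism.

Regularity says that $x\mapsto exe$ is a homomorphism $S\to eSe$, and it preserves the actions on $\Bbbk_\alpha$ and $\Bbbk_\beta$. It induces a chain map $\theta_\gamma:C\to C'_\gamma$ which kills all symbols with $\sigma(s)\not\ge\gamma$. The induced map $C_\gamma\to C'_\gamma$ is left inverse to the inclusion, so it is a quasi-isomorphism too. Hence $(\theta_\gamma):C\to\bigoplus_{\gamma\ge\alpha\vee\beta}C'_\gamma$ respects the filtrations and is a quasi-isomorphism on each quotient. It is therefore a quasi-isomorphism.

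Finally, $\Ext^i_{FS}(F_\alpha,F_\beta)$ is dual to $\Tor_i^{FS}(F_\beta,F_\alpha)$.
\end{proof}

\begin{corollary} \label{finite}
For every band $S$, the space $BS$ is homotopy equivalent to a finite simply connected complex.
\end{corollary}

\begin{proof}
By Theorem~\ref{ext}, applied to $S^+$, the group $\bigoplus_nH_n(S)$ is finitely generated. For a simply connected CW complex this suffices~\cite[Proposition~4C.1]{hatcher}.
\end{proof}

\begin{remarks} \label{examples}
\textbf{(1)} If $S$ is left regular, then $\LL(\beta,\gamma)$ has a least element unless $\gamma=\beta$. Only the summand for $\gamma=\beta$ remains, and we recover the formula of~\cite{mss15}. For $S=\Pi_n$, the poset $\RR(\alpha,\gamma)$ is the boundary of a product of permutohedra. It is a sphere of dimension $\ell(\alpha)-\ell(\gamma)-1$, where $\ell$ counts the blocks of a set partition. In degree one, this gives Schocker's quiver.

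\textbf{(2)} The pairs in $\Pi_n\times\Pi_n^{\mathrm{op}}$ whose entries have equal support form a regular band $J_n$, the Janus monoid of Aguiar and Mahajan~\cite{am}. Here both $\LL$ and $\RR$ are spheres, so
$$
\dim\Ext^i_{FJ_n}(F_\alpha,F_\beta)
=\#\{\,\gamma\ge\alpha\vee\beta\mid \ell(\alpha)+\ell(\beta)-2\ell(\gamma)=i\,\}.
$$
The band $J_2$ is Fiedorowicz's example with $BJ_2\simeq\Sph^2$.
\end{remarks}

\section{The Solomon-Tits semigroup} \label{s4}

The elements of $\Pi=\Pi_n$ are the tuples $P=(P_1,\ldots,P_l)$ of disjoint non-empty sets with union $[n]$. The product $PQ$ lists the non-empty sets $P_i\cap Q_j$ in lexicographic order of $(i,j)$. This makes $\Pi$ a unital band. The element $(\{1\},\ldots,\{n\})$ is a left zero, so $B\Pi$ is contractible. Put
$$
\flag(P)=\{P_1,\ P_1\cup P_2,\ \ldots,\ [n]\}.
$$
Then $Q\in P\Pi$ if and only if $\flag(Q)\supseteq\flag(P)$, and in this case we write $Q\le P$. The right ideals of $\Pi$ are the lower sets of this partial order.

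We use two forms of Quillen's Theorem~A~\cite[\S1]{quillen73}. An order-preserving map $f$ is a homotopy equivalence if all the posets $\{x\mid f(x)\le y\}$ are contractible. A cofibred functor with contractible fibres is a homotopy equivalence. In particular, the latter applies to the projection from the Grothendieck construction of a diagram of contractible categories.

Let $N$ be a unital band. A functor $\varphi$ from a poset to $N$ is a family of elements $\varphi(p,q)\in N$, for $p\le q$, with $\varphi(p,p)=1$ and $\varphi(p,q)\varphi(q,r)=\varphi(p,r)$.

\begin{lemma} \label{approx}
For every map $g:\Sph^k\to BN$, there are a right ideal $I$ of some $\Pi_n$, a functor $\varphi:I\to N$ and a homotopy equivalence $h:BI\to\Sph^k$ such that $B\varphi\simeq g\circ h$.
\end{lemma}

\begin{proof}
By simplicial approximation for simplicial sets~\cite{kan}, $g$ is homotopic to a simplicial map from an iterated barycentric subdivision of a triangulation of $\Sph^k$ to the nerve of $N$. This subdivision is the nerve of a finite poset $\XX$, so the simplicial map is a functor $\XX\to N$. It remains to find an order-preserving homotopy equivalence $I\to\XX$.

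Replacing each element by the lower set it generates, we may assume that $\XX$ is a family of non-empty subsets of some $[n]$, ordered by inclusion. Let
$$
I=\{\,P\in\Pi_n\mid\flag(P)\cap\XX\neq\emptyset\,\},
$$
and let $\XX'$ be the set of non-empty chains in $\XX$, ordered by reverse inclusion. The map $I\to\XX'$, $P\mapsto\flag(P)\cap\XX$, preserves order. The elements sent weakly below a chain $c$ have a greatest element, namely the set composition with flag $c\cup\{[n]\}$. So this map is a homotopy equivalence. The map $\XX'\to\XX$, $c\mapsto\min c$, is the usual homotopy equivalence from a barycentric subdivision. Their composite is the required map.
\end{proof}

Given $I$ and $\varphi$, we let the unital band $\Pi\times N$ act on the finite set $\Lambda=I\times N$ by
\begin{equation} \label{action}
(P,x)\cdot(Q,y)=\big(PQ,\ \varphi(PQ,P)\,xy\big).
\end{equation}
This is a right action, since $\varphi(PQQ',PQ)\varphi(PQ,P)=\varphi(PQQ',P)$.

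\begin{proposition} \label{encode}
The projection $B(\Lambda,\Pi\times N)\to B(I,\Pi)$ is a homotopy equivalence. Furthermore, there is a homotopy equivalence $B(\Lambda,\Pi\times N)\simeq BI$ under which the projection to $BN$ corresponds to $B\varphi$, up to homotopy.
\end{proposition}

\begin{proof}
Let $\DD$ be the full subcategory of $(I\act\Pi)\times I$ on the pairs $(P,P')$ with $P\le P'$. It has an arrow $(P,P')\to(PQ,P'')$ for each $Q\in\Pi$ and each $P''\ge P'$ in $I$. Define a functor $\Phi:\DD\to\Lambda\act(\Pi\times N)$ by sending $(P,P')$ to $(P,\varphi(P,P'))$, and the above arrow to $(Q,\varphi(P',P''))$. This is consistent with~\eqref{action}.

The three projections
$$
\Lambda\act(\Pi\times N)\to I\act\Pi,\qquad \DD\to I\act\Pi,\qquad \DD\to I
$$
are Grothendieck constructions. Their fibres are $N\act N$, the posets $I_{\ge P}$, and the categories $P'\Pi\act\Pi$, respectively. The transition functors are left multiplication by $\varphi(PQ,P)$ in the first case, and inclusions in the other two. All these fibres are contractible, by Lemma~\ref{contr} or because there is a least element. So the three projections are homotopy equivalences.

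The functor $\Phi$ commutes with the projections to $I\act\Pi$, hence it is a homotopy equivalence as well. Its composite with the projection to $N$ is $\DD\to I\xrightarrow{\varphi}N$.
\end{proof}

\section{Extensions from below and from above} \label{s5}

We now give the two constructions which attach cells to $BN$. For use in Section~\ref{s7}, we also record that they can be repeated over any larger band.

Call an inclusion $N\subseteq M$ of unital bands \emph{movable} if the following holds. Whenever $N$ is a submonoid of a unital band $N'$, there is a unital band $M'$, containing $M$ as a submonoid and $N'$ as a subsemigroup, such that $M\cap N'=N$ and the pair $(BM',BM\cup BN')$ is thin. Note that $BM\cup BN'$ is simply connected, and that the homology of this pair is the homology of the cokernel of the injective chain map
\begin{equation} \label{square}
C_*(M)/C_*(N)\longrightarrow C_*(M')/C_*(N').
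\end{equation}

\begin{lemma} \label{compose}
If $N\subseteq M$ and $M\subseteq M_2$ are movable, then so is $N\subseteq M_2$.
\end{lemma}

\begin{proof}
Given $N'$, choose first $M'$ and then $M_2'$. We have $M_2\cap N'=M\cap N'=N$. By excision, the pair $(BM_2\cup BM',BM_2\cup BN')$ has the homology of $(BM',BM\cup BN')$. Now use the exact sequence of the triple $BM_2\cup BN'\subseteq BM_2\cup BM'\subseteq BM_2'$.
\end{proof}

The first construction adjoins a rectangular band as a new minimal ideal. This is a standard device in semigroup theory; see~\cite{dr} for its use in realising groups by bands.

\begin{theorem} \label{below}
Let $N$ be a unital band, $k\ge1$ and $g:\Sph^k\to BN$. There is a movable inclusion $N\subseteq M$ such that $BN\subseteq BM$ extends to a map
$$
BN\cup_g D^{k+1}\longrightarrow BM
$$
whose relative homology is free abelian of finite rank and concentrated in degree $2$.
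\end{theorem}

\begin{proof}
\emph{Step 1.} Choose $I$ and $\varphi$ as in Lemma~\ref{approx}. Put $N_1=\Pi\times N$, and let $\Lambda$ be the $N_1$-set~\eqref{action}. The inclusion $N\to N_1$, $x\mapsto(1,x)$, and the projection $N_1\to N$ are mutually inverse up to homotopy.

Let $K=N_1\times\Lambda$ and $M=N_1\sqcup K$. Extend the product of $N_1$ by
$$
s\,(t,\lambda)=(st,\lambda),\qquad
(t,\lambda)\,s=(t,\lambda s),\qquad
(t,\lambda)(t',\mu)=(t,\mu).
$$
This product is associative and idempotent, so $M$ is a unital band. It acts on $\Lambda$ if we put $\lambda\cdot(t,\mu)=\mu$. Then $\Lambda\cong(1,\lambda)M$ for any $\lambda\in\Lambda$. Hence $\Z\Lambda$ is a projective right $\Z M$-module and $B(\Lambda,M)$ is contractible.

Let $Y$ be obtained by gluing $B(\Lambda,M)$ to $BN_1$ along the projection of its subcomplex $B(\Lambda,N_1)$. The inclusion $BN_1\subseteq BM$ and the projection of $B(\Lambda,M)$ define a map $Y\to BM$. The space $Y$ is a mapping cone of $B(\Lambda,N_1)\to BN_1$. By Proposition~\ref{encode}, it is homotopy equivalent to $BN\cup_gD^{k+1}$, compatibly with the inclusions of $BN$.

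\emph{Step 2.} Let $V$ be the kernel of the augmentation $\Z\Lambda\to\Z$. There is an exact sequence of complexes
\begin{equation} \label{three}
0\to\frac{C_*(V;M)}{C_*(V;N_1)}\to
\frac{C_*(\Z\Lambda;M)}{C_*(\Z\Lambda;N_1)}\to
\frac{C_*(M)}{C_*(N_1)}\to0.
\end{equation}
We compute the homology of its first term. As a left $N_1$-set, $M$ is free on the elements $1$ and $(1,\lambda)$, $\lambda\in\Lambda$. The elements of $K$ act on $\Lambda$ as constant maps, so they annihilate $V$. Multiplication therefore gives an exact sequence of right $\Z M$-modules
$$
0\to V\otimes_\Z\Z\Lambda\to V\otimes_{\Z N_1}\Z M\to V\to0,
$$
where $M$ acts on $V\otimes_\Z\Z\Lambda$ through the second factor only. This module is projective, and its homology is $V$ in degree $0$. By Lemma~\ref{shapiro}, the middle module has homology $H_*(V;N_1)$. It follows that the first term of~\eqref{three} has homology $V$ in degree $1$, and no other homology.

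The middle term of~\eqref{three} is the cellular chain complex of $(Y,BN_1)$. Hence the relative homology of $Y\to BM$ is $V$, concentrated in degree $2$.

\emph{Step 3.} Let $N$ be a submonoid of $N'$. Repeat the construction for $N'$ with the same $I$ and $\varphi$. Then $\Lambda\subseteq\Lambda'$, the band $M$ is a submonoid of $M'$, and $M\cap N'=N$. The sequence~\eqref{three} embeds in its analogue for $N'$.

On the middle terms this embedding is a quasi-isomorphism. Indeed, $B(\Lambda,M)$ and $B(\Lambda',M')$ are contractible, while $B(\Lambda,N_1)$ and $B(\Lambda',N_1')$ both project to $B(I,\Pi)$ by homotopy equivalences. On the homology of the first terms, it induces the inclusion $V\subseteq V'$. Thus the cokernel on the third terms has homology $V'/V\cong\Z[\Lambda'\setminus\Lambda]$, concentrated in degree $2$. The same holds for~\eqref{square}, since $N\subseteq N_1$ and $N'\subseteq N_1'$ are weak equivalences.
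\end{proof}

\stars

The second construction requires a normal form for classes in $H_2(N)$. A \emph{polygon} in $N$ consists of elements $e$, $a_i$, $b_i$ of $N$, indexed by $i\in\Z/m$ for some $m\ge2$, such that
\begin{equation} \label{polygon}
ea_i=e,\qquad a_ie=a_i,\qquad b_ia_i=b_ia_{i+1}
\end{equation}
for all $i$. It determines the $2$-cycle
$$
\sum_i\big([b_i|a_{i+1}]-[b_i|a_i]\big)\in C_2(N).
$$

\begin{lemma} \label{htwo}
If $N$ is a unital band, then every class in $H_2(N)$ is represented by a polygon.
\end{lemma}

\begin{proof}
Let $e$ have least support. Then $exe=e$ for all $x\in N$, by~\eqref{support}. Expanding the boundary of $[e|x|y]-[ex|y|e]+[e|y|e]$, we find that
$$
[x|y]\equiv[ex|ye]-[exy|e]+[ey|e]-[e|ye]+\big([e|y]-[e|xy]+[e|x]\big)
$$
modulo boundaries. The term in brackets is the image of $\partial[x|y]$ under the linear map $[z]\mapsto[e|z]$. Hence every $2$-cycle is homologous to a cycle
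$$
\sum_{b\in eN,\ a\in Ne}n_{b,a}\,[b|a].
$$
Here $ba=e$, so that $\sum n_{b,a}([a]-[e]+[b])=0$. Since $eN\cap Ne=\{e\}$, the rows and columns of the matrix $(n_{b,a})$ not indexed by $e$ have sum zero. The remaining row and the remaining column then have a common sum. This sum is the coefficient of $[e]$ in the boundary, so it is zero as well.

Thus $(n_{b,a})$ is a $1$-cycle in the complete bipartite graph on disjoint copies of $eN$ and $Ne$. The graph is connected, so the cycle is given by a closed walk $a_0,b_0,a_1,\ldots,b_{m-1},a_0$. Inserting steps back and forth, we may assume $m\ge2$. The relations~\eqref{polygon} hold for these elements.
\end{proof}

\begin{theorem} \label{above}
Let $N$ be a unital band and $\zeta\in H_2(N)$. There is a movable inclusion $N\subseteq M$ such that $H_*(BM,BN)$ is infinite cyclic, concentrated in degree $3$, and generated by a class with boundary $\zeta$.
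\end{theorem}

\begin{proof}
\emph{Step 1.} Represent $\zeta$ by a polygon. Let $E$ be the unital band with elements $1$ and $q_i$, $i\in\Z/m$, where $q_iq_j=q_j$. Put $N_1=N\times E$. By Lemma~\ref{contr}, the inclusion $N\to N_1$, $x\mapsto(x,1)$, and the projection $N_1\to N$ are mutually inverse up to homotopy.

Replace $e$, $a_i$, $b_i$ by $(e,q_0)$, $(a_i,q_0)$, $(b_i,q_i)$, keeping the old names. We obtain a polygon in $N_1$ which represents $\zeta$ and for which the left ideals $N_1b_i$ are pairwise disjoint.

\emph{Step 2.} Let $R$ be the left $N_1$-set obtained from $N_1\times\Z/m$ by identifying $(x,i)$ with $(x,i+1)$ whenever $x\in N_1b_i$. Write $x^{(i)}$ for the class of $(x,i)$. By~\eqref{polygon}, there are maps of left $N_1$-sets
$$
\rho_0,\rho_1:R\to N_1,\qquad \rho_0(x^{(i)})=x,\qquad\rho_1(x^{(i)})=xa_i.
$$
On the set $J=(\{0\}\times R)\sqcup(\{1\}\times eR)$, define
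$$
(\varepsilon,r)(\delta,r')=(\varepsilon,\rho_\delta(r)\,r').
$$
This product is associative, because each $\rho_\delta$ commutes with the action of $N_1$. The elements $(0,r)$ are clearly idempotent. If $x\in eN_1$, then $\sigma(x)\le\sigma(e)\le\sigma(a_i)$, hence $xa_ix=x$. So the elements $(1,x^{(i)})$ of $J$ are idempotent too.

Let $M=J^+$, and embed $N_1$ in $M$ by $x\mapsto(0,x^{(0)})$. We shall use the elements
$$
u_i=(0,1^{(i)}),\qquad
w_i=(0,b_i^{(i)})=(0,b_i^{(i+1)}),\qquad
v=(1,e^{(0)}).
$$
The identity of $N_1$ is $u=u_0$. For all $i$, we have
\begin{equation} \label{rules}
u_iu=u,\qquad u_iv=a_i,\qquad w_iu=w_ib_i=b_i.
\end{equation}

\emph{Step 3.} The set $Mu$ consists of the elements $(\varepsilon,x^{(0)})$ of $J$. As a right $N_1$-set, it is isomorphic to $N_1\sqcup eN_1$. Hence $\Z[Mu]$ is projective over $\Z N_1$, and
$$
\Z[Mu]\otimes_{\Z N_1}\Z\cong\Z\Omega,
$$
where $\Omega=\{0,1\}$ and $(\varepsilon,r)$ acts on $\Omega$ as the constant map with value $\varepsilon$. Lemma~\ref{shapiro} gives $H_*(N_1)\cong H_*(M;\Z\Omega)$. Under this isomorphism, the map $H_*(N_1)\to H_*(M)$ is induced by the augmentation $\Z\Omega\to\Z$. The kernel $U$ of the augmentation is isomorphic to $\Z M/\Z J$. Thus
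$$
H_{n+1}(BM,BN_1)\cong H_n(M;U),
$$
and the boundary map of the pair is induced, up to sign, by $U\subseteq\Z\Omega$.

The left ideal $Mu_i$ consists of the elements $(\varepsilon,x^{(i)})$ of $J$, and $Mw_i$ consists of those among them with $x\in N_1b_i$. By Step~1, the sets $Mw_i$ are pairwise disjoint. So $J$ arises from the disjoint union of the sets $Mu_i$ by identifying the copies of $Mw_i$ in $Mu_i$ and $Mu_{i+1}$. This gives a projective resolution
\begin{equation} \label{resolution}
0\to\bigoplus_i\Z[Mw_i]\to\bigoplus_i\Z[Mu_i]\to\Z M\to U\to0,
\end{equation}
in which $w_i$ maps to its copy in $Mu_{i+1}$ minus its copy in $Mu_i$. Applying $\Z\otimes_{\Z M}-$ to the projective terms yields the augmented chain complex of an $m$-gon, shifted up by one. Hence $H_*(M;U)$ is infinite cyclic, concentrated in degree $2$, with generator $\sum_iw_i$.

\emph{Step 4.} The bar resolution for $N_1$ induces a projective resolution of $\Z\Omega$. It has basis elements $y[x_1|\cdots|x_n]$ with $y\in Mu$ and $x_j\in N_1$, and
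$$
\partial(y[x])=yx-y,\qquad \partial(y[x|x'])=yx[x']-y[xx']+y[x].
$$
We lift the inclusion $U\subseteq\Z\Omega$ to the two resolutions by
$$
1\mapsto v-u,\qquad
u_i\mapsto u[a_i],\qquad
w_i\mapsto b_i[b_i|a_{i+1}]-b_i[b_i|a_i].
$$
By~\eqref{rules}, the image of each idempotent generator is fixed by that generator, so these rules define module maps. They commute with the differentials, because $u_i(v-u)=a_i-u=\partial(u[a_i])$ and
$$
w_iu[a_{i+1}]-w_iu[a_i]=b_i[a_{i+1}]-b_i[a_i]
=\partial\big(b_i[b_i|a_{i+1}]-b_i[b_i|a_i]\big).
$$
The last equality uses $b_i^2=b_i$ and $b_ia_i=b_ia_{i+1}$. After applying $\Z\otimes_{\Z M}-$, the generator $\sum_iw_i$ is sent to the cycle of the polygon. Its class is $\zeta$.

\emph{Step 5.} Let $N$ be a submonoid of $N'$. Steps~1 to~3 use only the relations~\eqref{polygon}, so they apply to the same polygon in $N'$. An element $x\in N_1$ lies in $N_1'b_i$ if and only if $xb_i=x$, that is, if and only if it lies in $N_1b_i$. Hence $R\subseteq R'$, the band $M$ is a submonoid of $M'$, and $M\cap N'=N$. The resolution~\eqref{resolution} maps to its analogue for $M'$, generators to generators. So~\eqref{square} is a quasi-isomorphism.
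\end{proof}

For example, the trivial band and $m=2$ give a band with seven elements and classifying space $\Sph^3$. Applied to $J_2$ and $d$ times a generator of $H_2(J_2)$, the theorem gives the Moore space $\Sph^2\cup_dD^3$.

\section{Realisation of homotopy types} \label{s6}

The two constructions together attach one prescribed cell and change nothing else.

\begin{proposition} \label{cell}
Let $N$ be a unital band, $k\ge1$ and $g:\Sph^k\to BN$. There is a movable inclusion $N\subseteq M$ such that $BN\subseteq BM$ extends to a homotopy equivalence $BN\cup_gD^{k+1}\to BM$.
\end{proposition}

\begin{proof}
Put $Y=BN\cup_gD^{k+1}$, and choose $N\subseteq M_0$ as in Theorem~\ref{below}. The map $Y\to BM_0$ is an isomorphism on $H_n$ for $n\neq2$. Since $Y$ is simply connected,
$$
H_2(M_0)=H_2(Y)\oplus\Z\zeta_1\oplus\cdots\oplus\Z\zeta_t
$$
for some classes $\zeta_j$ of infinite order. Apply Theorem~\ref{above} successively to the images of $\zeta_1,\ldots,\zeta_t$. At each stage the class has infinite order, so the boundary map of the new pair is injective. Hence that stage removes one summand $\Z\zeta_j$ and leaves the other homology groups unchanged. For the resulting band $M$, the map $Y\to BM$ is a homology isomorphism of simply connected complexes. Movability follows from Lemma~\ref{compose}.
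\end{proof}

\begin{theorem} \label{realise}
Let $N$ be a unital band, let $X$ be homotopy equivalent to a finite simply connected complex, and let $f:BN\to X$ be any map. There are a movable inclusion $N\subseteq M$ and a homotopy equivalence $h:BM\to X$ with $h|_{BN}\simeq f$.
\end{theorem}

\begin{proof}
By Proposition~\ref{cell} and Lemma~\ref{compose}, it is enough to extend $f$ to a homotopy equivalence by attaching finitely many cells of dimension at least $2$.

The total relative homology $H_*(f)$ is finitely generated, by Corollary~\ref{finite}, and it vanishes in degrees $0$ and $1$. Let $d$ be least with $H_d(f)\neq0$. Choose $t$ generators of this group, and choose them to be a basis if the group is free. By the relative Hurewicz theorem they come from $\pi_d(f)$. Attach $d$-cells accordingly, and extend $f$ to a map $f'$. Then $H_n(f')=0$ for $n\le d$, and $H_n(f')=H_n(f)$ for $n>d+1$. Furthermore, there is an exact sequence
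$$
0\to H_{d+1}(f)\to H_{d+1}(f')\to\Z^t\to H_d(f)\to0.
$$
After finitely many rounds, the relative homology is therefore free and concentrated in one degree. One more round makes it zero.
\end{proof}

Taking $N$ to be trivial and recalling Corollary~\ref{finite}, we obtain Fiedorowicz's conjecture and a converse.

\begin{corollary} \label{types}
A CW complex is homotopy equivalent to the classifying space of a unital band if and only if it is homotopy equivalent to a finite simply connected complex.
\end{corollary}

\begin{corollary} \label{yoneda}
For every finite simply connected complex $X$, there is a unital band $S$ such that $\Ext^*_{FS}(F,F)\cong H^*(X;F)$ as graded algebras, for all fields $F$.

The algebras $\Ext^*_{\Q S}(\Q,\Q)$, with $S$ a unital band, are exactly the finite-dimensional graded-commutative algebras $A$ with $A^0=\Q$ and $A^1=0$.
\end{corollary}

\begin{proof}
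The first claim is immediate from Corollary~\ref{types}. For the second, recall that the algebras $A$ described are exactly the rational cohomology rings of finite simply connected complexes~\cite{quillen69,sullivan}.
\end{proof}

\begin{remark} \label{not-regular}
If $S$ is unital and regular, then Theorem~\ref{ext} writes $H_2(S)$ as a sum of groups $\tilde H_1(\LL*\RR)$, with $\LL$ and $\RR$ both empty or both non-empty. Such a group is zero or equal to $\tilde H_0(\LL)\otimes\tilde H_0(\RR)$, hence free. So no such $S$ realises $\Sph^2\cup_dD^3$ for $d\ge2$, and the direct sum formula of Theorem~\ref{ext} fails for general bands.
\end{remark}

\begin{remark}
Passing from bands to arbitrary finite semigroups $S$ yields no further finite complexes. Let $e$ be an idempotent in the minimal ideal of $S$. Then $G=eSe$ is a finite group, and it maps onto $\pi_1(BS)$ because $[x]=[exe]$ there. By Miller's theorem~\cite{miller}, every map from $BG$ to a finite complex is null-homotopic. So $BS$ is simply connected whenever it is homotopy equivalent to a finite complex.
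\end{remark}

\section{The homotopy category} \label{s7}

Let $\Ho$ be obtained from the category of bands and homomorphisms by formally inverting the weak equivalences. Our aim is to show that its morphisms $S\to T$ correspond bijectively to the homotopy classes of maps $BS\to BT$.

\subsection{Factorisation}

Movability allows us to pass from factorisations up to homotopy to factorisations in $\Ho$.

\begin{lemma} \label{factor}
Let $S$ be a band, let $S^+\subseteq M$ be movable, and let $\iota:S\to M$ be the inclusion. Suppose $j:S\to T$ is a homomorphism of bands such that $Bj\simeq g\circ B\iota$ for some map $g:BM\to BT$. Then $j=\theta\circ\iota$ for some morphism $\theta:M\to T$ in $\Ho$.
\end{lemma}

\begin{proof}
Put $N'=T^+\times(S^+)^0$. The map $x\mapsto(j^+(x),x)$ embeds $S^+$ as a submonoid of $N'$. The inclusion $T\to T^+$ is a weak equivalence, and so is the projection $N'\to T^+$, by Lemma~\ref{contr}. We may therefore assume that $T=N'$ and that $j$ is the inclusion. After a homotopy, $g$ restricts to the inclusion on $BS^+$.

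Choose $M'$ as in the definition of movability. The map $g$ and the identity of $BN'$ define a map $BM\cup BN'\to BN'$. It extends to $BM'$, by Lemma~\ref{thin}. Apply Theorem~\ref{realise} to this extension to obtain $M'\subseteq M''$. The inclusion $N'\to M''$ is then a weak equivalence. Let $\theta$ be the inclusion $M\to M''$ followed by the inverse of this weak equivalence.
\end{proof}

\subsection{Wedge sums}

Let $S_1,\ldots,S_r$ be bands, where $r\ge2$. Put $N_i=S_i^+$, with identity $1_i$, and $A=N_1\sqcup\cdots\sqcup N_r$. The elements of the free product of the \emph{semigroups} $N_i$ are the non-empty words over $A$ in which adjacent letters lie in different $N_i$. Identify two words of length at least $2$ if they have the same first letter and the same last letter. This is a congruence, and the quotient is
$$
W=W(S_1,\ldots,S_r)=A\sqcup K,
$$
where $K=A\times A$ is an ideal with product $(a,b)(a',b')=(a,b')$. Thus $W$ is a band, and $\first(w),\last(w)\in A$ are defined for all $w\in W$. The construction is functorial in each $S_i$, and omitting an argument gives a subband. The space $BW$ contains $\bigvee_iBS_i$.

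\begin{lemma} \label{wedge-thin}
The pair $(BW,\bigvee_iBS_i)$ is thin.
\end{lemma}

\begin{proof}
Put $M=W^+$, and let $M$ act on $A$ by $a\cdot w=\last(aw)$. Then $A\cong\kappa M$ for each $\kappa\in K$. Hence $B(A,M)$ is contractible, and $\Z K$ is a projective right $\Z M$-module.

The set $1_iM=N_i\sqcup(N_i\times A)$ is a free left $N_i$-set. Its quotient by $N_i$ is a right $M$-set $\Gamma_i=\{*_i\}\sqcup A$, and Lemma~\ref{shapiro} gives $H_*(N_i)\cong H_*(\Z\Gamma_i;M)$. Let $\Gamma$ be the union of the $\Gamma_i$, glued along $A$. Since $B(A,M)$ is contractible,
$$
H_n(\Z\Gamma;M)\cong\bigoplus_iH_n(S_i)\qquad(n\ge1).
$$
The natural map from this group to $H_n(M)=H_n(W)$ is induced by the augmentation $\Z\Gamma\to\Z$. Let $V$ be the kernel of the augmentation.

The elements of $K$ act on $\Gamma$ as constant maps. So $V$ is a module for
$$
\Z M/\Z K\cong\Z\times\Z N_1\times\cdots\times\Z N_r.
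$$
We have $\Gamma1_i=\{*_i\}\sqcup N_i$, so the component $V1_i$ is the free $\Z N_i$-module on $1_i-*_i$. The remaining component is a free abelian group. Thus $V$ is projective over $\Z M/\Z K$, and it has projective dimension at most one over $\Z M$. Consequently, $H_n(V;M)=0$ for $n\ge2$, and $H_1(V;M)$ is free abelian.

The long exact sequence now shows that $\bigoplus_iH_n(S_i)\to H_n(W)$ is bijective for $n\ge3$, and injective with free cokernel for $n=2$. Both spaces are simply connected, so the claim follows.
\end{proof}

\begin{proposition} \label{retraction}
There are retractions $\pi:BW(S_1,\ldots,S_r)\to\bigvee_iBS_i$ which commute, up to homotopy, with homomorphisms of the $S_i$ and with the inclusions obtained by omitting arguments.
\end{proposition}

\begin{proof}
For elements $x,y$ of a band $N$, let $\langle x,y\rangle\in H_2(N)$ be the class of the cycle
$$
[x|y]-[x|x]-[y|y]+[xy|xy].
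$$
This cycle is $[x|y]$ minus the image of $\partial[x|y]$ under $[z]\mapsto[z|z]$. Hence the linear map $[x|y]\mapsto\langle x,y\rangle$ sends every cycle to its own class. In particular, it kills boundaries.

For $x,y\in W$, put $c(x,y)=\langle\last(x),\first(y)\rangle\in H_2(N_i)$ if both letters lie in the same $N_i$, and $c(x,y)=0$ otherwise. We claim that
$$
c(y,z)-c(xy,z)+c(x,yz)-c(x,y)=0
$$
in $\bigoplus_iH_2(N_i)$, for all $x,y,z\in W$.

If $y\in K$, then $\last(xy)=\last(y)$ and $\first(yz)=\first(y)$, so the terms cancel in pairs. Suppose $y\in N_i$, and put $a=\last(x)$, $b=\first(z)$. If $a,b\in N_i$, the expression is the value of $\langle\,,\rangle$ on $\partial[a|y|b]$, which is zero. If $a\notin N_i$, the first two terms cancel and the last two vanish. The case $b\notin N_i$ is symmetric.

Thus $c$ induces a homomorphism $H_2(W)\to\bigoplus_iH_2(N_i)\cong\bigoplus_iH_2(S_i)$ which is left inverse to the natural map. By Lemmas~\ref{thin} and~\ref{wedge-thin}, it is induced by a retraction $\pi$. The definition of $c$ is natural in both senses stated. So the two composites to be compared agree on the wedge and on $H_2$, and they are homotopic by Lemma~\ref{thin}.
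\end{proof}

\subsection{The equivalence}

We can now construct an inverse of $B$ on morphisms.

\begin{theorem} \label{equivalence}
The functor $B$ induces an equivalence from $\Ho$ to the homotopy category of finite simply connected CW complexes.
\end{theorem}

\begin{proof}
By Corollaries~\ref{finite} and~\ref{types}, it remains to show that $B$ is bijective on each set of morphisms. If $j$ is a homomorphism defined on $W(S_1,\ldots,S_r)$, we write $j_i$ for its restriction to $S_i$.

\emph{Step 1.} Let $f:BS_1\to BS_2$ be a homotopy class, and put $W=W(S_1,S_2)$. Consider
$$
t_f=(f,\id)\circ\pi:BW\longrightarrow BS_2.
$$
By Theorem~\ref{realise}, there are a movable inclusion $W^+\subseteq M$ and a homotopy equivalence $h:BM\to BS_2$ with $h\circ B\iota\simeq t_f$, where $\iota:W\to M$ is the inclusion. Fix such a choice for each $f$. Then $\iota_2$ is a weak equivalence, and we define
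$$
\Psi(f)=\iota_2^{-1}\circ\iota_1:S_1\longrightarrow S_2
$$
in $\Ho$. By construction, $B\Psi(f)=f$.

Suppose $j:W\to T$ is any homomorphism such that $Bj$ factors through $t_f$ up to homotopy. By Lemma~\ref{factor}, $j=\theta\circ\iota$ for some $\theta$ in $\Ho$. Therefore
\begin{equation} \label{universal}
j_1=j_2\circ\Psi(f).
\end{equation}

\emph{Step 2.} Let $f:BS_1\to BS_2$ and $g:BS_2\to BS_3$. Apply Theorem~\ref{realise} to the map
$$
(g\circ f,\,g,\,\id)\circ\pi:BW(S_1,S_2,S_3)\longrightarrow BS_3,
$$
after adjoining an identity. We obtain an inclusion $j:W(S_1,S_2,S_3)\to T$ for which $j_3$ is a weak equivalence. By Proposition~\ref{retraction}, the displayed map restricts on the three two-fold wedges to $g\circ t_f$, $t_g$ and $t_{g\circ f}$, up to homotopy. So~\eqref{universal} gives
$$
j_1=j_2\circ\Psi(f),\qquad j_2=j_3\circ\Psi(g),\qquad j_1=j_3\circ\Psi(g\circ f).
$$
As $j_3$ is invertible, $\Psi(g\circ f)=\Psi(g)\circ\Psi(f)$.

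In particular, $\Psi(\id)$ is idempotent. It is also invertible, since both $\iota_1$ and $\iota_2$ are weak equivalences when $f=\id$. Hence $\Psi(\id)$ is the identity.

\emph{Step 3.} Let $\psi:S\to T$ be a homomorphism, and let $\iota:W(T,T)\to M$ be the inclusion chosen for the identity of $BT$. By Step~2, $\iota_1=\iota_2$ in $\Ho$. Put $j=\iota\circ W(\psi,\id)$. Proposition~\ref{retraction} shows that $t_{\id}\circ BW(\psi,\id)\simeq t_{B\psi}$, so $Bj$ factors through $t_{B\psi}$. Now~\eqref{universal} reads
$$
\iota_1\circ\psi=\iota_2\circ\Psi(B\psi).
$$
It follows that $\Psi(B\psi)=\psi$.

Thus $\Psi B$ is an endofunctor of $\Ho$ which fixes all homomorphisms, and hence also the inverses of weak equivalences. It is therefore the identity. Together with $B\Psi(f)=f$, this proves the theorem.
\end{proof}

\begin{remarks}
\textbf{(1)} The theorem also holds for unital bands and identity-preserving homomorphisms. Indeed, the forgetful functor and $S\mapsto S^+$ become inverse equivalences after localisation, by means of the natural weak equivalences $S\to S^+$ and $M^+\to M$.

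\textbf{(2)} Every homotopy class $BS\to BT$ is represented by two inclusions of bands $S\subseteq M\supseteq T$, the second of which is a weak equivalence. For instance, if $BS\simeq\Sph^k$, then the homotopy group $\pi_k(\Sph^2)$ is in bijection with the set of morphisms in $\Ho$ from $S$ to the five-element band $J_2$.
\end{remarks}

\end{document}
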